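\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\J}{\mathfrak J}
\newcommand{\fm}{\mathfrak M}
\newcommand{\cb}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\me}[1]{\mathrm e^{#1}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

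\title[Dynamical localization with power-law hopping]{Dynamical localization for one-dimensional\\ Anderson models with power-law hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We study the Anderson model on $\Z$ with hopping of size $|x-y|^{-r}$ and arbitrarily weak disorder. We prove dynamical localization on the whole spectrum for every $r>3/2$. For $r>2$ we obtain the optimal decay exponents of the Green's function and of the eigenfunction correlator, and for larger $r$ the single-site law may be singular. The proof uses the Helffer--Sj\"ostrand formula, a quantitative Jaffard lemma, and a version of that lemma for fractional moments.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Setting}
Put $\jb n=1+|n|$, let $r>1$, and let $J:\Z\to\C$ satisfy
\begin{align}
  \label{eq:J}
  J(-n)=\overline{J(n)},\qquad |J(n)|\le C_J\jb n^{-r}.
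\end{align}
Let $(V(x))_{x\in\Z}$ be independent random variables with a common law $\mu$. We assume that, for some $R>0$ and $\tau\in(0,1]$,
\begin{align}
  \label{eq:mu}
  \supp\mu\subset[-R,R],\qquad \mu(I)\le C_\mu|I|^\tau\quad\text{for all intervals } I.
\end{align}
For $\tau=1$ this says that $\mu$ has a bounded density $\rho$. For $\tau<1$, singular laws such as the Cantor measure are allowed. The operator of interest is
\begin{align}
  H=T+V\quad\text{in }\ell^2(\Z),\qquad (Tf)(x)=\sum_yJ(x-y)f(y).
\end{align}
The main examples are $J(n)=|n|^{-r}$, $n\ne0$, and the discrete fractional Laplacian $T=(-\Delta)^{\alpha}$, $0<\alpha<1$, for which $r=1+2\alpha$. No relation between $C_J$, $C_\mu$ and $R$ is imposed, so the disorder can be arbitrarily weak.

For $D\subset\Z$, let $H_D$ be the compression of $H$ to $\ell^2(D)$. Let $G_D(z)=(H_D-z)^{-1}$, extended by zero to $\ell^2(\Z)$, with matrix elements $G_D(x,y;z)$. The spreading of wave packets is measured by the eigenfunction correlator and the moments
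\begin{align}
  Q(x,y):=\sup_{\|f\|_\infty\le1}|f(H)(x,y)|,\qquad
  \fm_p:=\sup_{t\in\R}\sum_x\jb x^p\,|\me{-itH}(x,0)|^2 .
\end{align}
By \emph{dynamical localization} we mean that $\E\,\fm_p<\infty$ for some $p>0$. By the RAGE theorem it implies that $H$ almost surely has pure point spectrum. Pure point spectrum alone is compatible with nearly ballistic motion \cite{DJLS}. The question addressed here is whether dynamical localization holds at every disorder, as it does for nearest-neighbor hopping.

\subsection{Main results}
Let
\begin{align}
  \gamma_*:=\begin{cases} r,&\tau=1,\\ (r-1)\tau-1,&\tau<1.\end{cases}
\end{align}

\begin{theorem}
  \label{thm:main}
  Assume \eqref{eq:J}, \eqref{eq:mu}, and $r\tau>2$.

  {\rm(a)} For every $s\in(0,\tau)$ there is a constant $C$ such that
  \begin{align}
    \label{eq:FM}
    \E|G_D(x,y;z)|^s\le C\jb{x-y}^{-rs}
  \end{align}
  for all finite or infinite intervals $D$, all $x,y\in D$, and all $z\in\C\setminus\R$.

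  {\rm(b)} For every $\gamma<\gamma_*$ there is a constant $C$ such that
  \begin{align}
    \label{eq:Q}
    \E\,Q(x,y)\le C\jb{x-y}^{-\gamma},\qquad x,y\in\Z.
  \end{align}

  {\rm(c)} Suppose $\tau=1$ or $r>1+2/\tau$. Then $H$ almost surely has pure point spectrum, $\E\,\fm_p<\infty$ for $p<\gamma_*-1$, and $\fm_p<\infty$ almost surely for $p<2(\gamma_*-1)$.

  {\rm(d)} If $J$ decays exponentially, then for every $\tau\in(0,1]$ the right sides of \eqref{eq:FM} and \eqref{eq:Q} can be replaced by $C\me{-c|x-y|}$ with some $c>0$.
\end{theorem}

In particular, for a bounded density and any $r>2$, the mean square displacement is almost surely bounded in time. If $|J(n)|\ge c|n|^{-r}$ for $n\neq0$, the exponent in \eqref{eq:FM} is optimal, as the Neumann series at a large $z$ shows. The value $\gamma_*=r$ is then optimal as well, because $Q(x,y)\ge|J(x-y)|/\|H\|$ for $x\ne y$.

Under mild regularity assumptions we can go below $r=2$.

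\begin{theorem}
  \label{thm:main2}
  Assume \eqref{eq:J} with $r>3/2$, and $|J(n+1)-J(n)|\le C_J\jb n^{-r-1}$. Let $\mu$ have a compactly supported density of bounded variation. Then $\E\,\fm_p<\infty$ for some $p>0$.
\end{theorem}

This covers both main examples with uniformly distributed potential. For $J(n)=|n|^{-r}$, the range $r>3/2$ is the one in which all states are predicted to be localized at every disorder. For $1<r<3/2$, a vanishing fraction of delocalized states is predicted at one band edge \cite{deMoura}. We prove nothing for $r\le3/2$ or for laws with atoms. Theorem~\ref{thm:main2} does not identify the best $p$, and the conditions on $r$ for $\tau<1$ are unlikely to be optimal.

\subsection{Earlier results}
For nearest-neighbor hopping, localization at all energies and every disorder is classical \cite{KS,CKM}. Its proofs rest on a recursion of finite order, which is lost when $J$ has infinite range. Yeung and Oono \cite{YO} conjectured that localization persists for summable hopping, that the decay is that of the hopping, and that this does not depend on the type of disorder. See \cite{SWY} for a recent discussion.

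Much is known at strong disorder, in any dimension. The fractional moment method \cite{AM,Aizenman} allows power-law hopping, and \cite{DMR} proves the analogues of \eqref{eq:FM} and \eqref{eq:Q} for the fractional Laplacian with a strong potential of bounded density. H\"older continuous laws are treated, again at strong disorder, in \cite{Shi,JianSun} for large $r$ and in \cite{SWY} for faster decay. Bernoulli potentials near the spectral edge are studied for special hoppings in \cite{LSZ}.

For arbitrary disorder on $\Z$, Simon and Spencer \cite{SS} used stretches of potential that act as barriers to exclude absolutely continuous spectrum. Jak\v si\'c and Molchanov \cite{JM} proved pure point spectrum for a class of models with $r>8$. Very recently, Jiang and Shi \cite{JS1} obtained localization at arbitrary disorder for much slower decay; see also the sequel \cite{JS2}. The proof in \cite{JS1} combines barriers, spectral averaging, and a factorization of the long-range couplings through Hilbert--Schmidt operators. We therefore claim no novelty for pure point spectrum when $\mu$ has a density.

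The Simon--Wolff criterion \cite{SW} derives pure point spectrum from information at almost every energy. It does not control moments, and it does not apply to singular laws. As far as we know, the following were not available at weak disorder on the whole spectrum for any power $r$: dynamical localization, a Green's function bound that is uniform in the energy, and pure point spectrum for singular laws.

\subsection{Ingredients in the proof}
Our starting point is the method by which Merz \cite{Merz} proves a spectral multiplier theorem for fractional Hardy operators. He inserts a quantitative version \cite{GK,FS} of Jaffard's lemma \cite{Jaffard} into the Helffer--Sj\"ostrand formula \cite{HS}. As a result, smooth functions of a self-adjoint matrix inherit its polynomial off-diagonal decay, with the same exponent. We use this method in two ways.

First, for a smooth cutoff $\phi$ equal to one near $E$, we write
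\begin{align}
  \label{eq:split}
  G_D(E)=G_D(E)\phi(H_D)+g_E(H_D),\qquad g_E(\lambda)=\frac{1-\phi(\lambda)}{\lambda-E}.
\end{align}
Both $\phi(H_D)$ and $g_E(H_D)$ decay like $J$, uniformly in the potential. We show that every energy lies in a spectral gap of $T+W$ for some $W$ with values in $\supp\mu$. Where $V$ is close to such a $W$, the columns of $\phi(H_D)$ are small. This gives decay of the Green's function without a rate, but uniformly in the energy.

Second, we run the proof of the quantitative Jaffard lemma \cite[Section~6]{Merz} with fractional moments in place of the norm of the inverse. Localizing on a coarse scale and estimating the commutator with the cutoff leads to
\begin{align}
  \label{eq:renewal-intro}
  g\le C\one_{[x-L,x+L]}+k*g,\qquad g(y)=\E|G_D(y,x;E)|^s,
\end{align}
where $\|k\|_1\le1/2$ and $k$ decays like $\jb{\cdot}^{-rs}$. Iteration preserves this exponent. Inequality \eqref{eq:renewal-intro} is a finite-volume criterion in the spirit of \cite{ASFH}, and we prove it by resampling, as in \cite{AENSS}. The difficulty is that long-range hopping produces two Green's functions that are singular in the same variable. Treating them by Cauchy--Schwarz would force $s<\tau/2$. Lemma~\ref{lem:apriori} removes this restriction: averaging at one endpoint halves the order of the singularity at the other.

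For $r\le2$, the matrix elements of the commutator are no longer summable. It is still trace class, and we factor it, much as in \cite{JS1}. To estimate the factors at a fixed energy, we shift the potential along a square-summable profile. This is where the condition $r>3/2$ comes from.

\subsection*{Organization and notation}
Section~\ref{s:dyn} reduces the theorems to two estimates at real energies. Section~\ref{s:apriori} contains a priori bounds. In Section~\ref{s:inverse} we prove the two estimates, given the decay without a rate. That decay is established in Section~\ref{s:barrier}, using the gaps constructed in Section~\ref{s:gap}.

We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on $J$, $\mu$ and fixed exponents, but not on the energy, the volume, or the sites. From now on $D$ is a finite interval and $E$ is real. Since $\mu$ has no atoms, $G_D(E)$ exists almost surely for each $E$. The eigenprojections of $H_D$ are denoted by $P_\lambda$, and $E_0:=\|T\|+R$. We write $\E_y$ for integration over $V(y)$ only. Finally, for $b\in\Z$ let $\chi_b:=\one_{[b,\infty)}$ and $K_b:=[T,\chi_b]$, so that
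\begin{align}
  \label{eq:comm}
  \chi_bG_D-G_D\chi_b=G_DK_bG_D .
\end{align}

\section{From the Green's function to the dynamics}
\label{s:dyn}

Here we deduce the main results from two estimates, which are proved later. Under the assumptions of Theorem~\ref{thm:main}, Theorem~\ref{thm:inv} gives
\begin{align}
  \label{eq:key1}
  \E|G_D(x,y;E)|^s\lesssim\jb{x-y}^{-rs},\qquad 2/r<s<\tau,
\end{align}
with exponential decay if $J$ decays exponentially. Under the assumptions of Theorem~\ref{thm:main2}, fix exponents $1/4<\beta_0<\beta<(r-1)/2$. Lemma~\ref{lem:factor} provides a factorization
\begin{align}
  \label{eq:factor}
  K_b=F_b^*U_bF_b,\qquad \|U_b\|\le1,\qquad \|\jb{\cdot-b}^{\beta}F_b^*\|_\HS\lesssim1,
\end{align}
and Theorem~\ref{thm:inv2} states that, for $\theta=1/36$ and some $c>0$,
\begin{align}
  \label{eq:key2}
  \E\min\{1,\|F_aG_D(E)F_b^*\|\}^\theta\lesssim\jb{a-b}^{-c},\qquad a,b\in\Z.
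\end{align}

We also use two standard facts. The first is spectral averaging \cite{SW}: if $\mu$ has a bounded density $\rho$ and the random function $h\ge0$ does not depend on $V(x)$, then
\begin{align}
  \label{eq:specav}
  \E_x\,h(H_D)(x,x)\le\|\rho\|_\infty\int_\R h(E)\,dE.
\end{align}
The second is a weak-type bound \cite[Lemma~3.1]{AENSS}: for a Hermitian matrix $A$ and Hilbert--Schmidt operators $X,Y$, with a universal constant $C$,
\begin{align}
  \label{eq:weak}
  |\{E:\|X^*(A-E)^{-1}Y\|_\HS>t\}|\le C\,t^{-1}\|X\|_\HS\|Y\|_\HS .
\end{align}

Let $Q_D(x,y)=\sum_\lambda|P_\lambda(x,y)|$. The supremum defining $Q$ may be restricted to continuous $f$, and for those $f(H_D)\to f(H)$ strongly as $D\uparrow\Z$. By Fatou's lemma, \eqref{eq:Q} follows from the same bound for $Q_D$, uniformly in $D$.

\subsection{Bounded densities}
Let $\tau=1$. The following argument goes back to \cite{Aizenman}. Put
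$$
Q_s(x,y)=\sum_\lambda P_\lambda(x,x)^{1-s}|P_\lambda(y,x)|^s .
$$
Since $|P_\lambda(y,x)|^2\le P_\lambda(x,x)P_\lambda(y,y)$, we have $2Q_D(x,y)\le Q_s(x,y)+Q_s(y,x)$. The rational functions
$$
\Sigma(E)=V(x)-\frac1{G_D(x,x;E)},\qquad \Phi(E)=\frac{G_D(y,x;E)}{G_D(x,x;E)}
$$
do not depend on $V(x)$. If $P_\lambda(x,x)>0$, then $\Sigma(\lambda)=V(x)$ and $\Phi(\lambda)=P_\lambda(y,x)/P_\lambda(x,x)$. Hence $Q_s(x,y)=h(H_D)(x,x)$, where $h=|\Phi|^s\one_{\{|\Sigma|\le R\}}\one_{[-E_0,E_0]}$. Moreover, $h(E)\le(2R)^s|G_D(y,x;E)|^s$ for almost every $E$. Now \eqref{eq:specav} and \eqref{eq:key1} give $\E\,Q_D(x,y)\lesssim\jb{x-y}^{-rs}$ for every $s\in(2/r,1)$.

\subsection{Singular laws}
Let $\tau<1$. We compare the resonant energies of two independent boxes, an idea used in \cite{Chulaevsky}. Take $s\in(2/r,\tau)$, so that $(r-1)s>1$. We may assume $L:=\lfloor(|x-y|-1)/2\rfloor\ge2$. Let $\Lambda=D\cap[x-L,x+L]$ and $d(w)=L+1-|w-x|$. For $\delta>0$ put
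$$
Y(E)^2=\sum_{w\in\Lambda}d(w)^{2-2r}|G_\Lambda(x,w;E)|^2,\qquad
\cb_x=\spec(H_\Lambda)\cup\{E:Y(E)\ge\delta\}.
$$
Define $\cb_y$ in the same way around $y$. The two sets are independent. By \eqref{eq:key1}, for each fixed $E$,
$$
\PP(E\in\cb_x)\lesssim\delta^{-s}\sum_{w\in\Lambda} d(w)^{(1-r)s}\jb{w-x}^{-rs}\lesssim\delta^{-s}L^{(1-r)s}.
$$
The function $(Y(E)^2-\delta^2)\det(H_\Lambda-E)^2$ is a polynomial of degree $2|\Lambda|$. Thus $\cb_x$ is compact and has at most $3|\Lambda|$ boundary points. If $\cb_x\cap\cb_y$ is nonempty, its minimum is a boundary point of one of the sets and belongs to the other. By independence,
\begin{align}
  \label{eq:twobox}
  \PP(\cb_x\cap\cb_y\ne\emptyset)\lesssim\delta^{-s}L^{1-(r-1)s}.
\end{align}

An eigenvector $\psi$ of $H_D$ with eigenvalue $\lambda\notin\spec(H_\Lambda)$ satisfies
\begin{align}
  \label{eq:poisson}
  \one_\Lambda\psi=-G_\Lambda(\lambda)\,T\one_{D\setminus\Lambda}\psi .
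\end{align}
Apply Cauchy--Schwarz at the site $x$ and sum over an orthonormal eigenbasis. This gives
$$
\sum_{\lambda\notin\cb_x}P_\lambda(x,x)\le\delta^2\sum_{w\in\Lambda}d(w)^{2r-2}\|\one_{D\setminus\Lambda}T\delta_w\|^2\lesssim\delta^2\log L .
$$
So $Q_D(x,y)\lesssim\delta\sqrt{\log L}$ whenever $\cb_x$ and $\cb_y$ are disjoint. Since $Q_D\le1$, integrating the tail bound \eqref{eq:twobox} gives
$$
\E\,Q_D(x,y)\lesssim L^{1-(r-1)s}\log L .
$$

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}
Taking $s$ close to $\tau$ in the last two subsections proves (b).

In (a) we may assume $s>2/r$, by Jensen's inequality. For finite $D$, the function $z\mapsto G_D(x,y;z)$ is rational, has only simple real poles, and vanishes at infinity. Hence $|G_D(x,y;z)|^s$ is at most the Poisson integral of its boundary values, and \eqref{eq:key1} implies \eqref{eq:FM}. Infinite intervals follow by strong convergence and Fatou's lemma.

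The assumption in (c) gives $\gamma_*>1$. Since $Q\le1$,
$$
\fm_p\le\min\Big\{\sum_x\jb x^pQ(x,0),\ \Big(\sum_x\jb x^{p/2}Q(x,0)\Big)^2\Big\},
$$
so (b) yields both statements on moments. They hold for every initial site, and the RAGE theorem gives pure point spectrum.

For (d), suppose $|J(n)|\lesssim\me{-\nu|n|}$. We repeat the arguments above with the exponential form of \eqref{eq:key1}, using the weight $\me{-\nu d(w)}$ instead of $d(w)^{2-2r}$ in the definition of $Y$. \qed

\subsection{Proof of Theorem~\ref{thm:main2}}

\noindent{\bf Step 1: Few eigenvectors live on two separated blocks.}
Let $I$ be an interval of $L$ sites, let $[a,b)$ be the concentric interval of $3L$ sites, and put $\Lambda=D\cap[a,b)$. For a small $\kappa\in(0,1)$, let $\cb$ be the set of $E\in[-E_0,E_0]$ that belong to $\spec(H_\Lambda)$ or satisfy
$$
\|\one_IG_\Lambda(E)F_a^*\|+\|\one_IG_\Lambda(E)F_b^*\|>L^{1/2-\kappa}.
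$$
Let $m$ be an integer halfway between $a$ and $I$. By \eqref{eq:comm} and \eqref{eq:factor},
$$
\one_IG_\Lambda F_a^*=\one_IG_\Lambda\chi_mF_a^*+(\one_IG_\Lambda F_m^*)\,U_m\,(F_mG_\Lambda F_a^*).
$$
We have $\|\one_I\|_\HS=L^{1/2}$ and $\|\chi_mF_a^*\|_\HS\lesssim L^{-\beta}$. By \eqref{eq:weak}, outside a set of energies of measure $\lesssim L^{-\kappa}$,
$$
\|\one_IG_\Lambda\chi_mF_a^*\|\le L^{1/2-\beta+\kappa},\qquad \|\one_IG_\Lambda F_m^*\|\le L^{1/2+\kappa}.
$$
By \eqref{eq:key2}, $\|F_mG_\Lambda F_a^*\|\le L^{-3\kappa}$ outside a subset of $[-E_0,E_0]$ of expected measure $\lesssim L^{3\kappa\theta-c}$. The endpoint $b$ is treated symmetrically. For small $\kappa$ we conclude that $\E|\cb|\lesssim L^{-\kappa}$.

Next, $\one_\Lambda T\one_{[a,b)^c}=\one_\Lambda K_b\chi_b-\one_\Lambda K_a(1-\chi_a)$. By \eqref{eq:poisson}, an eigenvector of $H_D$ with eigenvalue outside $\cb$ therefore satisfies
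$$
\|\one_I\psi\|\le L^{1/2-\kappa}\big(\|F_a(1-\chi_a)\psi\|+\|F_b\chi_b\psi\|\big).
$$
Summing squares over an eigenbasis gives $\sum_{\lambda\notin\cb}\tr\one_IP_\lambda\lesssim L^{1-2\kappa}$. On the other hand, $\cb$ depends only on $V|_\Lambda$. So \eqref{eq:specav} gives $\E\sum_{\lambda\in\cb}P_\lambda(y,y)\lesssim L^{-\kappa}$ for $y\in D\setminus\Lambda$. If $I'\subset D\setminus\Lambda$ has at most $10L$ sites, it follows that
\begin{align}
  \label{eq:blocks}
  \E\sum_\lambda\|\one_{I'}P_\lambda\one_I\|_\HS^2
  \le\E\sum_\lambda\min\{\tr\one_IP_\lambda,\tr\one_{I'}P_\lambda\}\lesssim L^{1-\kappa}.
\end{align}

\medskip\noindent{\bf Step 2: Summing over scales.}
Let $m_x(L)=\sum_\lambda\sum_{|y-x|>L}|P_\lambda(y,x)|^2$. For $L\le|D|$, cover $D$ by at most $2|D|/L$ intervals of $L$ sites. Then \eqref{eq:blocks} bounds the expected total contribution of the pairs with $2L\le|y-x|<4L$ by $C|D|L^{-\kappa}$. Summing over dyadic scales, we find
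\begin{align}
  \label{eq:timeav}
  \frac1{|D|}\sum_{x\in D}\E\,m_x(L)\lesssim L^{-\kappa},\qquad L\ge1.
\end{align}

\medskip\noindent{\bf Step 3: The supremum over time.}
Let $\delta>0$ and $\ell\ge1$. The set $S=\{\lambda:P_\lambda(x,x)\ge\delta\}$ has at most $1/\delta$ elements. For $\lambda\notin S$ we have $|P_\lambda(y,x)|^2\le\delta P_\lambda(y,y)$, and so
$$
\sum_{\lambda\notin S}\|P_\lambda\delta_x\|^2\le m_x(\ell)+(2\ell+1)\delta .
$$
Using Cauchy--Schwarz on $S$ and orthogonality off $S$, we obtain
$$
\sup_t\sum_{|y-x|>L}|\me{-itH_D}(y,x)|^2\le\frac2\delta\, m_x(L)+2m_x(\ell)+2(2\ell+1)\delta .
$$
Choose $\delta=L^{-\kappa/2}$ and $\ell=L^{\kappa/4}$. By \eqref{eq:timeav}, for some $x$ in the middle third of $D$ the left side has expectation $\lesssim L^{-\kappa^2/4}$. Translate this site to the origin and let $|D|\to\infty$ with $L$ fixed. Fatou's lemma gives the same bound for $H$. Summing over dyadic $L$ shows that $\E\,\fm_p<\infty$ for $p<\kappa^2/4$. \qed

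\section{A priori bounds}
\label{s:apriori}

In this section the $V(x)$ are independent, but need not be identically distributed. We only require that their laws satisfy the relevant hypotheses with common constants. We abbreviate $G=G_D(E)$.

The first lemma refines the basic bound of \cite{AM}. Its proof compares $G$ with a Green's function that has an imaginary potential at one site; a related device appears in \cite{Graf}.

\begin{lemma}
  \label{lem:apriori}
  Assume \eqref{eq:mu}. Let $0<s<\tau$ and let $y\ne w$ be sites of $D$. Then there is $\zeta\in\C$, not depending on $V(y)$ or $V(w)$, such that
  \begin{align}
    \label{eq:half}
    \E_y|G(y,y)|^s\lesssim1,\qquad \E_y|G(y,w)|^s\lesssim|V(w)-\zeta|^{-s/2}.
  \end{align}
  In particular, $\E_w\E_y|G(y,w)|^s\lesssim1$.
\end{lemma}

\begin{proof}
  By \eqref{eq:mu},
  \begin{align}
    \label{eq:onesite}
    \E_y|V(y)-\sigma|^{-s}\lesssim(1+|\sigma|)^{-s},\qquad\sigma\in\C.
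  \end{align}
  The first bound follows, since $V(y)-1/G(y,y)$ does not depend on $V(y)$. By the Schur complement formula, there are $\alpha,\alpha'\in\R$ and $c\ge0$, not depending on $V(y)$ or $V(w)$, such that
  $$
  |G(y,w)|=\frac{c}{|(V(y)-\alpha)\xi-c^2|},\qquad \xi=V(w)-\alpha'.
  $$
  Apply \eqref{eq:onesite} with $\sigma=\alpha+c^2/\xi$, and put $\zeta=\alpha'-c^2/(\alpha+i)$. Then
  $$
  \E_y|G(y,w)|^s\lesssim\frac{c^s}{|\xi|^s|\sigma+i|^s}=\Big(\frac{c}{|\alpha+i|\,|V(w)-\zeta|}\Big)^s .
  $$
  Finally, $c/|\alpha+i|=(\im\zeta)^{1/2}\le|V(w)-\zeta|^{1/2}$.
\end{proof}

The remaining two lemmas use the assumptions of Theorem~\ref{thm:main2}.

\begin{lemma}
  \label{lem:factor}
  There are operators $F_b$ and $U_b$ satisfying \eqref{eq:factor}.
\end{lemma}

\begin{proof}
  By translation we may take $b=0$. Split each of the half-lines $\{u<0\}$ and $\{u\ge0\}$ into the intervals on which $2^j\le\jb u<2^{j+1}$. Let $I,I'$ be two such intervals on opposite sides, with indices $j\ge k$. The columns $f_v=\one_IT\delta_v$, $v\in I'$, satisfy $\|f_v\|\lesssim2^{j(1/2-r)}$ and $\|f_v-f_{v+1}\|\lesssim2^{j(-1/2-r)}$. With $v_1=\max I'$, summation by parts gives
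  $$
  \one_IT\one_{I'}=f_{v_1}\otimes\one_{I'}+\sum_{v\in I',\,v<v_1}(f_v-f_{v+1})\otimes\one_{I'\cap(-\infty,v]} .
  $$
  Thus this block has trace norm $\lesssim2^{k/2}2^{j(1/2-r)}$, and so does its adjoint. Since $2\beta<r-1$,
  $$
  \sum_{j\ge k\ge0}2^{(j+k)\beta}\,2^{k/2}\,2^{j(1/2-r)}<\infty .
  $$
  Hence the skew-adjoint matrix $S=\jb\cdot^\beta K_0\jb\cdot^\beta$ is trace class. Write $S=|S|^{1/2}U_0|S|^{1/2}$ with $\|U_0\|\le1$, and put $F_0=|S|^{1/2}\jb\cdot^{-\beta}$.
\end{proof}

For an operator $X$ with values in $\ell^2(\Z)$, let $[X]:=\inf_b\|\jb{\cdot-b}^{\beta_0}X\|_\HS$. By \eqref{eq:factor},
\begin{align}
  \label{eq:sizes}
  [\delta_x]=1,\qquad[F_b^*]\lesssim1,\qquad[\one_{\{|\cdot-b|\ge m\}}F_b^*]\lesssim m^{\beta_0-\beta}.
\end{align}
The next lemma is a substitute for \eqref{eq:weak} at a fixed energy.

\begin{lemma}
  \label{lem:shift}
  For nonrandom $X$ and $Y$, we have $\E\|X^*GY\|^{1/3}\lesssim([X][Y])^{1/3}$.
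\end{lemma}

\begin{proof}
  {\bf Step 1: A mixture representation.}
  Write a single-site density as $\rho=\int_0^\infty\one_{\{\rho>t\}}\,dt$. Up to null sets, $\{\rho>t\}$ is a union of $N(t)$ intervals, and $2\int N(t)\,dt$ is the total variation of $\rho$. On each such interval $I$, choose a smooth Whitney partition $\sum_{j\in\Z}\psi_j^2=\one_I$ with
  $$
  \|\psi_j\|_2^2\lesssim w_j,\qquad \|\psi_j'\|_2\lesssim w_j^{-1}\|\psi_j\|_2,\qquad w_j=2^{-|j|}|I| .
  $$
  So $V(u)$ can be sampled in two stages. We first choose a bump $\psi_u$ of width $w(u)$, and then draw $V(u)$ from the density $\psi_u^2/\|\psi_u\|_2^2$. Since $\sum_jw_j^{1/3}\lesssim1$ for each $I$, we have $\E\,w(u)^{-2/3}\lesssim1$.

  \medskip\noindent{\bf Step 2: Shifting the potential.}
  We may assume that $\jb{\cdot-a}^{\beta_0}X$ and $\jb{\cdot-b}^{\beta_0}Y$ have Hilbert--Schmidt norm at most one. On $D$ let
  $$
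  \eta(u)=\jb{u-a}^{-2\beta_0}+\jb{u-b}^{-2\beta_0},\qquad S(u)=\eta(u)\,w(u)^{2/3}.
  $$
  As $\beta_0>1/4$, we have $\|\eta\|_2\lesssim1$. By Step~1, both
  $$
  N_1=\Big(\sum_{u\in D}\frac{S(u)^2}{w(u)^2}\Big)^{1/2}\quad\text{and}\quad N_2=\|S^{-1/2}\one_DX\|_\HS\,\|S^{-1/2}\one_DY\|_\HS
  $$
  have bounded expectation.

  Condition on the bumps, and let $f$ be the resulting product density of $V|_D$. The partial derivatives of $\sqrt f$ are mutually orthogonal in $L^2$. Hence, for $v>0$,
  $$
  \|f-f(\cdot-vS)\|_1\le2\big\|\sqrt f-\sqrt f(\cdot-vS)\big\|_2\le2v\big\|S\cdot\nabla\sqrt f\big\|_2\lesssim vN_1 .
  $$
  With $A=S^{-1/2}(H_D-E)S^{-1/2}$, we have
  $$
  (H_D+vS-E)^{-1}=S^{-1/2}(A+v)^{-1}S^{-1/2}.
  $$
  We average over $v\in[0,t^{-1/2}]$ and use \eqref{eq:weak}. This shows that the conditional probability of $\|X^*GY\|>t$ is $\lesssim t^{-1/2}(N_1+N_2)$. Therefore $\PP(\|X^*GY\|>t)\lesssim t^{-1/2}$, and the claim follows.
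\end{proof}

\section{Quantitative inversion in the mean}
\label{s:inverse}

We now prove \eqref{eq:key1} and \eqref{eq:key2}. The input is Proposition~\ref{prop:qual} below. It states that, under the assumptions of either main theorem and for $0<s<\tau$,
\begin{align}
  \label{eq:qual}
  \epsilon_s(n):=\sup_{E,\,D}\ \sup_{|x-y|\ge n}\E|G_D(x,y;E)|^s\longrightarrow0\qquad(n\to\infty).
\end{align}

\begin{theorem}
  \label{thm:inv}
  Under the assumptions of Theorem~\ref{thm:main}, estimate \eqref{eq:key1} holds. If $J$ decays exponentially, its right side can be replaced by $\me{-c|x-y|}$.
\end{theorem}

The proof distinguishes whether the Green's function of a large box around $y$ is small near the boundary. If it is, we use the resolvent identity. If it is not, we resample the box and gain from the small probability of that event.

\begin{proof}
  {\bf Step 1: The coarse scale.}
  Fix $s<s'<\tau$, and let $\delta>0$ be a small number, chosen in Step~4. For an integer $L\geq1$ put $a(h)=\jb{|h|-L}^{-rs/2}$. Since $rs>2$, we have $\|a\|_1\lesssim1$ uniformly in $L$. Call two integers \emph{separated} if exactly one of them lies in $[-L,L]$. For separated $h,h'$ we have $|J(h-h')|^s\lesssim a(h)a(h')$. Hence the even functions
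  $$
  k_0(h)=\one_{\{|h|>L\}}\max_{|h'|\le L}\frac{|J(h-h')|^s}{a(h')},\qquad
  k_1(h)=\sum_{h'\text{ separated from }h}|J(h-h')|^s
  $$
  satisfy
  \begin{align}
    \label{eq:k}
    \|k_0\|_1+\|k_1\|_1\lesssim1\ \text{ uniformly in }L,\qquad k_0(h)+k_1(h)\le C_L\jb h^{-rs}.
  \end{align}

  Fix $x\in D$, write $G=G_D(E)$, and let $g(v)=\E|G(v,x)|^s$. This function vanishes off $D$ and is bounded, by Lemma~\ref{lem:apriori}. For $y\in D$ with $|y-x|>L$, put
  $$
  \Lambda=D\cap[y-L,y+L],\qquad Y=\sum_{w\in\Lambda}a(w-y)|G_\Lambda(y,w;E)|^s .
  $$
  Splitting the sum at $|w-y|=L/2$ gives $\E Y\lesssim\epsilon_s(L/2)+L^{1-rs/2}$. By \eqref{eq:qual}, we can choose $L=L(\delta)$, independent of $E$, $D$ and $y$, such that $\E Y\le\delta^2$. The event $\Omega=\{Y>\delta\}$ depends only on $V|_\Lambda$, and $\PP(\Omega)\le\delta$.

  \medskip\noindent{\bf Step 2: The good event.}
  The resolvent identity reads
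  $$
  G(y,x)=-\sum_{w\in\Lambda}\sum_{v\in D\setminus\Lambda}G_\Lambda(y,w;E)J(w-v)G(v,x).
  $$
  It implies
  \begin{align}
    \label{eq:good}
    \E\,\one_{\Omega^c}|G(y,x)|^s\le\delta\,(k_0*g)(y).
  \end{align}

  \medskip\noindent{\bf Step 3: The bad event.}
  Let $V'$ agree with $V$ off $\Lambda$ and be an independent copy on $\Lambda$. Let $H_D'$ and $G'$ be the corresponding operators. On $\ell^2(D)$,
  $$
  (H_D-E)\one_{D\setminus\Lambda}=\one_{D\setminus\Lambda}(H_D'-E)-\one_D[T,\one_\Lambda]\one_D .
  $$
  Multiply by $G$ from the left and by $G'$ from the right. Since $y\in\Lambda$ and $x\notin\Lambda$,
  \begin{align}
    \label{eq:resample}
    G(y,x)=\sum_{w,w'\in D}G(y,w)\,[T,\one_\Lambda](w,w')\,G'(w',x).
  \end{align}
  Only pairs with exactly one site in $\Lambda$ contribute. We claim that for such pairs
  \begin{align}
    \label{eq:decouple}
    \E\,\one_\Omega|G(y,w)|^s|G'(w',x)|^s\lesssim\delta^{1-s/s'}\big(g(w)+g(w')\big).
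  \end{align}

  Suppose first that $w\in\Lambda$, and condition on $V'$. The variables $V|_\Lambda$ keep their law. By H\"older's inequality and Lemma~\ref{lem:apriori}, the conditional expectation of $\one_\Omega|G(y,w)|^s$ is $\lesssim\delta^{1-s/s'}$. As $V'$ has the law of $V$, this gives \eqref{eq:decouple}.

  Now suppose that $w\notin\Lambda$ and $w'\in\Lambda$. Let $V''$ arise from $V'$ by resampling at $w$ and $w'$. The identity $G'=G''+G'(V''-V')G''$ gives
  $$
  |G(y,w)||G'(w',x)|\lesssim Z\,\big(|G''(w,x)|+|G''(w',x)|\big),
  $$
  where
  $$
  Z=|G(y,w)|\big(1+|G'(w',w')|+|G'(w',w)|\big).
  $$
  Condition on $V''$. The remaining variables are $V|_\Lambda$, $V(w)$ and $V'(w')$, and they are independent with law $\mu$. The variable $V(y)$ enters only $G$, and $V'(w')$ enters only $G'$. By \eqref{eq:half}, the integral of $Z^{s'}$ over these two variables is
  $$
  \lesssim|V(w)-\zeta|^{-s'/2}\big(1+|V(w)-\zeta'|^{-s'/2}\big),
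  $$
  where $\zeta,\zeta'$ do not depend on $V(w)$. By Cauchy--Schwarz and \eqref{eq:onesite}, the integral over $V(w)$ is bounded. Thus $\E[Z^{s'}\,|\,V'']\lesssim1$, and H\"older's inequality gives $\E[\one_\Omega Z^s\,|\,V'']\lesssim\delta^{1-s/s'}$. Since $V''$ has the law of $V$, \eqref{eq:decouple} follows.

  Combining \eqref{eq:resample} and \eqref{eq:decouple}, we obtain
  \begin{align}
    \label{eq:bad}
    \E\,\one_\Omega|G(y,x)|^s\le C_1\delta^{1-s/s'}(k_1*g)(y),
  \end{align}
  with $C_1$ independent of $\delta$ and $L$.

  \medskip\noindent{\bf Step 4: Iteration.}
  Let $k=\delta k_0+C_1\delta^{1-s/s'}k_1$. By \eqref{eq:k}, we can fix $\delta$, and with it $L$, so that $\|k\|_1\le1/2$. Then \eqref{eq:good} and \eqref{eq:bad} give \eqref{eq:renewal-intro} on all of $\Z$. Since $g$ is bounded, iteration yields
  $$
  g\le C\sum_{n\ge0}k^{*n}*\one_{[x-L,x+L]} .
  $$
  We conclude as in \cite[Lemma~6.2]{Merz}. If $h_1+\dots+h_n=h$, then $\jb{h_j}\ge\jb h/n$ for some $j$. Therefore
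  $$
  k^{*n}(h)\lesssim n^{1+rs}\,2^{-n}\jb h^{-rs},\qquad n\geq1,
  $$
  and summing over $n$ proves \eqref{eq:key1}. If $J$ decays exponentially, so does $k$. Then $\sum_hk(h)\me{c|h|}\le3/4$ for small $c>0$, and the same series gives $g(y)\lesssim\me{-c|y-x|}$.
\end{proof}

For $r\le2$ we use a recursion between scales instead.

\begin{theorem}
  \label{thm:inv2}
  Under the assumptions of Theorem~\ref{thm:main2}, estimate \eqref{eq:key2} holds.
\end{theorem}

\begin{proof}
  Let $q(n)$ be the supremum of the left side of \eqref{eq:key2} over $E$, $D$ and $b-a\ge n$. Restrict $F_a$ and $F_b$ to the sites within distance $\ell$ of $a$ and $b$. By Lemma~\ref{lem:shift} and \eqref{eq:sizes}, the error tends to zero in probability as $\ell\to\infty$, uniformly in the other parameters. What remains involves $(2\ell+1)^2$ matrix elements of $G_D$. Hence \eqref{eq:qual} implies $q(n)\to0$.

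  Let $b-a\ge2n$, and choose $m\in(a,b)$ at distance at least $n$ from both. Let $G_-$ and $G_+$ be the Green's functions of $D\cap(-\infty,m)$ and $D\cap[m,\infty)$, and put $G^0=G_-+G_+$. With $\Sigma=2\chi_m-1$, the hopping across $m$ is
  $$
  \Delta=K_m\Sigma=F_m^*U_mF_m\Sigma=\Sigma F_m^*U_m^*F_m .
  $$
  From $G_D=G^0-G^0\Delta G^0+G^0\Delta G_D\Delta G^0$ we get
  $$
  \|F_aG_DF_b^*\|\le e_0+(\Theta_-+e_-)(\Theta_++e_+)(1+X),
  $$
  where
  \begin{align*}
    \Theta_-&=\|F_aG_-F_m^*\|,& \Theta_+&=\|F_mG_+F_b^*\|,& X&=\|F_m\Sigma G_D\Sigma F_m^*\|,\\
    e_-&=\|F_aG_+F_m^*\|,& e_+&=\|F_mG_-F_b^*\|,& e_0&=\|F_aG^0F_b^*\|.
  \end{align*}
  By Lemma~\ref{lem:shift} and \eqref{eq:sizes}, the moments of order $1/3$ are $\lesssim1$ in the first row and $\lesssim n^{(\beta_0-\beta)/3}$ in the second. Since $\Theta_\pm\le\min\{1,\Theta_\pm\}(1+\Theta_\pm)$, H\"older's inequality shows that
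  $$
  \|F_aG_DF_b^*\|\le\min\{1,\Theta_-\}\min\{1,\Theta_+\}\,Z+Z',
  $$
  with $\E Z^{1/9}\lesssim1$ and $\E(Z')^{1/9}\lesssim n^{(\beta_0-\beta)/9}$. The variables $\Theta_-$ and $\Theta_+$ are independent. We take the power $\theta=1/36$ and apply H\"older's inequality with exponents $4/3$ and $4$. The result is
  $$
  q(2n)\le Cq(n)^{3/2}+Cn^{(\beta_0-\beta)\theta}.
  $$
  For large $n$ the first term is at most $q(n)/2$. As $q$ is nonincreasing, $q(n)\lesssim n^{-c}$ for some $c>0$.
\end{proof}

\section{Resolvent calculus and barriers}
\label{s:barrier}

The aim of this section is the following statement.

\begin{proposition}
  \label{prop:qual}
  Under the assumptions of Theorem~\ref{thm:main} or of Theorem~\ref{thm:main2}, \eqref{eq:qual} holds for all $0<s<\tau$.
\end{proposition}

For a matrix $A$ on $\Z$, let $\|A\|_{\J_r}=\sup_{x,y}\jb{x-y}^r|A(x,y)|$. The quantitative Jaffard lemma provides $M=M(r)$ such that
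\begin{align}
  \label{eq:jaffard}
  \|A^{-1}\|_{\J_r}\le C_r\|A^{-1}\|\big(1+\|A\|_{\J_r}\|A^{-1}\|\big)^M
\end{align}
whenever $\|A\|_{\J_r}<\infty$ and $A$ is invertible on $\ell^2(\Z)$. See \cite[Theorem~2]{FS} or \cite[Theorem~6.1]{Merz}.

Let $A$ be self-adjoint with $\|A\|\le E_0$ and $\|A\|_{\J_r}\lesssim1$. For $z$ in a bounded set, \eqref{eq:jaffard} gives
\begin{align}
  \label{eq:res}
  \|(A-z)^{-1}\|_{\J_r}\lesssim|\im z|^{-M-1}.
\end{align}
Fix an integer $M'\ge M+2$. A function $f\in C_c^\infty(\R)$ has a compactly supported almost-analytic extension $\tilde f$ with $|\bar\partial\tilde f(z)|\lesssim\|f\|_{C^{M'+1}}|\im z|^{M'}$. The Helffer--Sj\"ostrand formula reads
\begin{align}
  \label{eq:HS}
  f(A)=\frac1\pi\int_\C\bar\partial\tilde f(z)\,(A-z)^{-1}\,d^2z .
\end{align}
As in \cite[Lemma~7.1]{Merz}, we insert \eqref{eq:res}, after cutting $f$ off outside a neighborhood of $[-E_0,E_0]$. This yields
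\begin{align}
  \label{eq:calculus}
  \|f(A)\|_{\J_r}\lesssim\|f\|_{C^{M'+1}([-E_0-1,E_0+1])}.
\end{align}
In particular, this applies to $A=H_D\oplus0$, uniformly in $D$ and $V$.

Now fix an energy $E_*$. By Proposition~\ref{prop:gap} below, there are $\eta>0$ and $W:\Z\to\supp\mu$, taking at most two values, such that $T+W$ has no spectrum in $[E_*-3\eta,E_*+3\eta]$. We call $B=[b-\ell,b+\ell]$ a \emph{barrier} if
$$
|V(u)-W(u-b)|\le\eta\qquad\text{for all }u\in B .
$$
In the rest of this section, constants may depend on $E_*$, but not on $\ell$.

\begin{lemma}
  \label{lem:barrier}
  Let $B=[b-\ell,b+\ell]\subset D$ be a barrier, let $|E-E_*|\le\eta/2$, and let $|u-b|\le\ell/2$. Then $G=G_D(E)$ satisfies
  $$
  |G(x,u)|\lesssim\jb{x-u}^{-r}+\sum_{v\in D}|G(x,v)|\min\{\ell^{1-r},\jb{v-u}^{-r}\},\qquad x\in D.
  $$
\end{lemma}

\begin{proof}
  Choose $\phi\in C_c^\infty((E_*-2\eta,E_*+2\eta))$ equal to one on $[E_*-\eta,E_*+\eta]$. By \eqref{eq:calculus}, the matrices $\phi(H_D)$ and $g_E(H_D)$ in \eqref{eq:split} are bounded in the norm $\|\cdot\|_{\J_r}$. It remains to show that $\|\phi(H_D)\delta_u\|\lesssim\ell^{1-r}$.

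  Let $W'$ equal $V$ on $B$ and $W(\cdot-b)$ elsewhere, and put $A=T+W'$. Then $\phi(A)=0$. The entries of $\Delta=A-(H_D\oplus0)$ are $\lesssim\jb{v-v'}^{-r}$, and they vanish on $B\times B$. By \eqref{eq:res},
  \begin{align*}
    \|\Delta(A-z)^{-1}\delta_u\|
    &\lesssim|\im z|^{-M-1}\sum_{(v,v')\notin B\times B}\jb{v-v'}^{-r}\jb{v'-u}^{-r}\\
    &\lesssim|\im z|^{-M-1}\,\ell^{1-r},
  \end{align*}
  because $|v-v'|\ge\ell/4$ or $|v'-u|\ge\ell/4$ in every term. Now apply \eqref{eq:HS} to $\phi(H_D\oplus0)-\phi(A)$ and use the resolvent identity. The additional resolvent costs a factor $|\im z|^{-1}$, which is allowed since $M'\ge M+2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:qual}]
  By Lemma~\ref{lem:apriori} with a larger exponent, it suffices to prove that $G(x,y)\to0$ in probability, uniformly. For $|E|\ge E_0+2$, this follows from \eqref{eq:calculus}. By compactness, we may then restrict to $|E-E_*|\le\eta/2$ for a fixed $E_*$.

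  \medskip\noindent{\bf Step 1: Planting a barrier.}
  Let $x,y\in D$ with $y-x\ge n$, where $n$ is much larger than $\ell$. The middle third of $[x,y]$ contains $N\gtrsim n/\ell$ disjoint intervals $B_j$ of $2\ell+1$ sites. The events $\Omega_j=\{B_j\text{ is a barrier}\}$ are independent. They have a common probability $p_\ell\ge p_0^{2\ell+1}$, where
  $$
  p_0=\min_u\mu([W(u)-\eta,W(u)+\eta])>0 .
  $$
  The variable $(Np_\ell)^{-1}\sum_j\one_{\Omega_j}$ has mean one and variance at most $(Np_\ell)^{-1}$. Hence every event $\mathcal E$ satisfies
  \begin{align}
    \label{eq:plant}
    \PP(\mathcal E)\le\max_j\PP(\mathcal E\,|\,\Omega_j)+(Np_\ell)^{-1/2}.
  \end{align}
  From now on we condition on $\Omega_j$ and write $b$ for the center of $B_j$. The $V(u)$ are still independent. Each law is either $\mu$ or the normalized restriction of $\mu$ to an interval of mass at least $p_0$. So Section~\ref{s:apriori} applies, with constants independent of $\ell$.

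  \medskip\noindent{\bf Step 2: Cutting at the barrier.}
  In the setting of Theorem~\ref{thm:main}, take $s\in(2/r,\tau)$ and let
  $$
  \|f\|_b=\Big(\sum_u\jb{u-b}^{-rs/2}|f(u)|^s\Big)^{1/s}.
  $$
  In the setting of Theorem~\ref{thm:main2}, take $s\in(1/r,1)$ and let $\|f\|_b=\|F_bf\|$. In both cases $|\langle f,K_bf'\rangle|\lesssim\|f\|_b\|f'\|_b$. So \eqref{eq:comm} gives
  \begin{align}
    \label{eq:cut}
    |G(x,y)|\lesssim\|G\delta_x\|_b\,\|G\delta_y\|_b .
  \end{align}
  We use Lemma~\ref{lem:apriori} in the first case, and Lemma~\ref{lem:shift} with \eqref{eq:sizes} in the second. They show that $\|G\delta_y\|_b$ is bounded in probability, and that $\|\one_{\{|\cdot-b|>m\}}G\delta_x\|_b\to0$ in probability as $m\to\infty$. Both statements are uniform in all other parameters.

  For the remaining $2m+1$ sites we use Lemma~\ref{lem:barrier}. If $|u-b|\le m\le\ell/2$, then
  $$
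  \E\big[|G(u,x)|^s\,\big|\,\Omega_j\big]\lesssim n^{-rs}+\sum_{v\in\Z}\min\{\ell^{1-r},\jb v^{-r}\}^s .
  $$
  The sum tends to zero as $\ell\to\infty$, since $rs>1$. In \eqref{eq:plant} and \eqref{eq:cut}, we now let $n\to\infty$, then $\ell\to\infty$, and finally $m\to\infty$.
\end{proof}

\section{Opening a spectral gap}
\label{s:gap}

It remains to construct the potential $W$.

\begin{proposition}
  \label{prop:gap}
  Under the assumptions of Theorem~\ref{thm:main} or of Theorem~\ref{thm:main2}, for every $E\in\R$ there is $W:\Z\to\supp\mu$, taking at most two values, such that $E\notin\spec(T+W)$.
\end{proposition}

The mechanism is Bragg reflection. A weak oscillating potential couples each right-moving wave of energy $E$ to a left-moving one. Some care is needed because one frequency can couple several pairs of waves, and because $\supp\mu$ need not contain an interval.

\begin{proof}
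  In Fourier space, $T$ is multiplication by the real continuous function $\hat J(k)=\sum_nJ(n)\me{-ink}$ on $\T=\R/2\pi\Z$.

  \medskip\noindent{\bf Step 1: Critical values.}
  We claim that $E-a$ is a regular value of $\hat J$ for $\mu$-almost every $a$.

  In the setting of Theorem~\ref{thm:main2}, the function $(1-\me{ik})\hat J(k)$ is $C^1$, so $\hat J$ is $C^1$ away from $0$. We count $\hat J(0)$ as a critical value. The claim then follows from Sard's theorem.

  In the setting of Theorem~\ref{thm:main}, we have $(r-1)\tau>1$. So $\hat J$ lies in the H\"older class $C^\alpha$ for some noninteger $\alpha>1/\tau$. Following \cite{Yomdin}, divide $\T$ into $N$ equal arcs. On each arc, a Taylor polynomial $P$ of degree $\lfloor\alpha\rfloor$ satisfies $|\hat J-P|\le CN^{-\alpha}$ and $|\hat J'-P'|\le CN^{1-\alpha}$. The critical points in the arc lie in $\{|P'|\le CN^{1-\alpha}\}$. This set has boundedly many components, and on each of them $P$ varies by $O(N^{-\alpha})$. The critical values are therefore covered by $O(N)$ intervals of length $O(N^{-\alpha})$. Since $N^{1-\alpha\tau}\to0$, the claim follows from \eqref{eq:mu}.

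  \medskip\noindent{\bf Step 2: Coincidences of frequencies.}
  The regular values form an open set. Near each of them, the solutions of $\hat J(k)=\lambda$ are finitely many $C^1$ functions $k_1(\lambda),\dots,k_m(\lambda)$. Their derivatives are $u_j=1/v_j$, where $v_j=\hat J'(k_j)\neq0$. Consider the property
  \begin{align}
    \label{eq:coinc}
    k_p-k_q=k_{p'}-k_{q'}\ \text{in }\T\quad\Longrightarrow\quad u_p-u_q=u_{p'}-u_{q'} .
  \end{align}
  It can fail only at a simple zero of one of the functions $k_p-k_q-k_{p'}+k_{q'}$, hence only for countably many $\lambda$. As $\mu$ has no atoms, we can fix $a\in\supp\mu$ such that $\lambda=E-a$ is regular and satisfies \eqref{eq:coinc}. If $m=0$, we take $W\equiv a$. Otherwise the signs of the $v_j$ alternate around $\T$, so exactly half of them are positive.

  \medskip\noindent{\bf Step 3: A gap for the effective matrix.}
  We pair off the indices $1,\dots,m$ in rounds $l=1,2,\dots$. In round $l$, choose among the unpaired indices one index $i_l$ with maximal $u$ and one index $j_l$ with minimal $u$. Put $\theta_l=k_{i_l}-k_{j_l}$. If $p,q$ are unpaired and $k_p-k_q=\theta_l$, then \eqref{eq:coinc} forces $u_p=u_{i_l}>0$ and $u_q=u_{j_l}<0$. All such pairs $(p,q)$ are therefore disjoint, and we declare them paired. Let $l(p)$ be the round in which $p$ is paired.

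  For a large $\varrho$, let $c_l=\varrho^{3^{-l}}$ and define the symmetric $m\times m$ matrix
  $$
  \mathsf M_{pq}=\sum_lc_l\big(\one_{\{k_p-k_q=\theta_l\}}+\one_{\{k_p-k_q=-\theta_l\}}\big).
  $$
  Let $\xi\in\R$, and multiply $\xi\diag(v_j)+\mathsf M$ on both sides by $\diag(c_{l(j)}^{-1/2})$. Consider the contribution of round $l$ to the entry $(p,q)$. If $l(p),l(q)\ge l$, it equals one when $p,q$ form a pair of round $l$, and zero otherwise. If $\min\{l(p),l(q)\}<l$, it is at most $2c_lc_{l-1}^{-1/2}=2c_l^{-1/2}$. Up to an error that vanishes as $\varrho\to\infty$, we thus obtain a direct sum of blocks
  $$
  \begin{pmatrix}\xi v_p/c_l&1\\1&\xi v_q/c_l\end{pmatrix},\qquad v_pv_q<0 .
  $$
  Their inverses are bounded uniformly in $\xi$ and $\varrho$. We fix a large $\varrho$, and then rescale all $c_l$ by a common factor so that $2\sum_lc_l\le1$. We obtain
  \begin{align}
    \label{eq:dirac}
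    C_0:=\sup_{\xi\in\R}\|(\xi\diag(v_j)+\mathsf M)^{-1}\|<\infty .
  \end{align}

  \medskip\noindent{\bf Step 4: Rounding to two values.}
  Since $\supp\mu$ has no isolated points, there are arbitrarily small $\epsilon\ne0$ with $a+2\epsilon\in\supp\mu$. For such an $\epsilon$, let
  $$
  \tilde k_j=k_j-\epsilon u_j,\qquad w(n)=2\sum_lc_l\cos\big((\tilde k_{i_l}-\tilde k_{j_l})n\big)\in[-1,1].
  $$
  We claim that there is $\sigma:\Z\to\{\pm1\}$ such that, for all finite intervals $I$ and all $p,q$,
  \begin{align}
    \label{eq:round}
    \Big|\sum_{n\in I}(\sigma(n)-w(n))\,\me{i(\tilde k_q-\tilde k_p)n}\Big|\le8m^2 .
  \end{align}
  This follows from the rounding argument of \cite{BG}, which we recall. The vectors $e(n)=(\me{i(\tilde k_q-\tilde k_p)n})_{p,q}$ lie in a real vector space of dimension $d=2m^2$. Start with $\sigma=w$ and scan $[-N,N]$ from left to right. Whenever more than $d$ scanned values lie in $(-1,1)$, move them along a linear dependence of the corresponding $e(n)$ until one reaches $\pm1$. At the end, round the remaining values. When the site $n$ has been processed, $\sum_{-N\le n'\le n}(\sigma(n')-w(n'))e(n')=0$. Afterwards at most $d$ of these values change, each by at most $2$. This gives \eqref{eq:round} for $I\subset[-N,N]$, and we pass to a subsequential limit as $N\to\infty$.

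  \medskip\noindent{\bf Step 5: Invertibility.}
  Put $W=a+\epsilon(1+\sigma)$, which takes its values in $\{a,a+2\epsilon\}$. We show that
  $$
  A=\epsilon^{-1}(T+W-E)=\epsilon^{-1}(T-\lambda)+1+\sigma
  $$
  is invertible. For a large $\Gamma$, let $\Pi$ be the Fourier projection onto the union of the arcs $|k-\tilde k_j|\le\Gamma|\epsilon|$. For small $\epsilon$ these arcs are disjoint. Each $f\in\operatorname{ran}\Pi$ is then an orthogonal sum $f(n)=\sum_j\me{i\tilde k_jn}f_j(n)$, where $f_j$ has frequencies $\epsilon\xi$ with $|\xi|\le\Gamma$. We compute $\Pi A\Pi$ in these coordinates, as $\epsilon\to0$ with $\Gamma$ fixed.

  First, since $u_jv_j=1$, we have uniformly in $|\xi|\le\Gamma$
  $$
  \epsilon^{-1}\big(\hat J(\tilde k_j+\epsilon\xi)-\lambda\big)+1=v_j\xi+o(1).
  $$
  Second, if $k_p-k_q=\theta_l$, then $\tilde k_p-\tilde k_q=\tilde k_{i_l}-\tilde k_{j_l}$ by \eqref{eq:coinc}. Otherwise these two frequencies stay a positive distance apart. Hence $\Pi w\Pi$ acts as the matrix $\mathsf M$ for small $\epsilon$. Third, the difference sequence of $\overline{f_p}f_q$ has $\ell^1$ norm at most $2\Gamma|\epsilon|\|f_p\|\|f_q\|$. Summation by parts and \eqref{eq:round} give $\|\Pi(\sigma-w)\Pi\|\le16m^3\Gamma|\epsilon|$. By \eqref{eq:dirac}, $\Pi A\Pi$ therefore has an inverse on $\operatorname{ran}\Pi$ of norm at most $2C_0$, provided $\epsilon$ is small.

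  Let $\Pi^\perp=1-\Pi$. We have $|\hat J(k)-\lambda|\ge c\dist(k,\{k_1,\dots,k_m\})$ on $\T$. For large $\Gamma$, the operator $\Pi^\perp A\Pi^\perp$ thus has an inverse on $\operatorname{ran}\Pi^\perp$ of norm at most $C/\Gamma$, with $C$ independent of $\Gamma$ and $\epsilon$. Finally, $\|\Pi A\Pi^\perp\|=\|\Pi\sigma\Pi^\perp\|\le1$. We choose $\Gamma>4CC_0$ and then $\epsilon$ small. The Schur complement of $\Pi^\perp A\Pi^\perp$ is then invertible, and so is $A$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aizenman} M.~Aizenman, Localization at weak disorder: some elementary bounds, \emph{Rev. Math. Phys.} 6 (1994), 1163--1182.

\bibitem{AENSS} M.~Aizenman, A.~Elgart, S.~Naboko, J.~H. Schenker, and G.~Stolz, Moment analysis for localization in random Schr\"odinger operators, \emph{Invent. Math.} 163 (2006), 343--413.

\bibitem{AM} M.~Aizenman and S.~Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, \emph{Comm. Math. Phys.} 157 (1993), 245--278.

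\bibitem{ASFH} M.~Aizenman, J.~H. Schenker, R.~M. Friedrich, and D.~Hundertmark, Finite-volume fractional-moment criteria for Anderson localization, \emph{Comm. Math. Phys.} 224 (2001), 219--253.

\bibitem{BG} I.~B\'ar\'any and V.~S. Grinberg, On some combinatorial questions in finite-dimensional spaces, \emph{Linear Algebra Appl.} 41 (1981), 1--9.

\bibitem{CKM} R.~Carmona, A.~Klein, and F.~Martinelli, Anderson localization for Bernoulli and other singular potentials, \emph{Comm. Math. Phys.} 108 (1987), 41--66.

\bibitem{Chulaevsky} V.~Chulaevsky, From fixed-energy localization analysis to dynamical localization: an elementary path, \emph{J. Stat. Phys.} 154 (2014), 1391--1429.

\bibitem{deMoura} F.~A.~B.~F. de Moura, A.~V. Malyshev, M.~L. Lyra, V.~A. Malyshev, and F.~Dom\'inguez-Adame, Localization properties of a one-dimensional tight-binding model with nonrandom long-range intersite interactions, \emph{Phys. Rev. B} 71 (2005), 174203.

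\bibitem{DJLS} R.~del Rio, S.~Jitomirskaya, Y.~Last, and B.~Simon, Operators with singular continuous spectrum, IV, \emph{J. Anal. Math.} 69 (1996), 153--200.

\bibitem{DMR} M.~Disertori, R.~Maturana Escobar, and C.~Rojas-Molina, Decay of the Green's function of the fractional Anderson model and connection to long-range SAW, arXiv:2306.02860.

\bibitem{FS} Q.~Fang and C.~E. Shin, Norm-controlled inversion of Banach algebras of infinite matrices, \emph{C. R. Math. Acad. Sci. Paris} 358 (2020), 407--414.

\bibitem{Graf} G.~M. Graf, Anderson localization and the space-time characteristic of continuum states, \emph{J. Stat. Phys.} 75 (1994), 337--346.

\bibitem{GK} K.~Gr\"ochenig and A.~Klotz, Norm-controlled inversion in smooth Banach algebras, II, \emph{Math. Nachr.} 287 (2014), 917--937.

\bibitem{HS} B.~Helffer and J.~Sj\"ostrand, \'Equation de Schr\"odinger avec champ magn\'etique et \'equation de Harper, in \emph{Schr\"odinger Operators}, Lecture Notes in Phys. 345, Springer, 1989, 118--197.

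\bibitem{Jaffard} S.~Jaffard, Propri\'et\'es des matrices ``bien localis\'ees'' pr\`es de leur diagonale et quelques applications, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7 (1990), 461--476.

\bibitem{JM} V.~Jak\v si\'c and S.~Molchanov, Localization for one dimensional long range random Hamiltonians, \emph{Rev. Math. Phys.} 11 (1999), 103--135.

\bibitem{JianSun} W.~Jian and Y.~Sun, Dynamical localization for polynomial long-range hopping random operators on $\Z^d$, \emph{Proc. Amer. Math. Soc.} 150 (2022), 5369--5381.

\bibitem{JS1} H.~Jiang and Y.~Shi, All-disorder localization for the one-dimensional Anderson model with power-law hopping, arXiv:2611.02724.

\bibitem{JS2} H.~Jiang and Y.~Shi, Localization for Anderson models with power-law hopping at non-subcritical decay exponents, arXiv:2612.05335.

\bibitem{KS} H.~Kunz and B.~Souillard, Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires, \emph{Comm. Math. Phys.} 78 (1980), 201--246.

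\bibitem{LSZ} S.~Liu, Y.~Shi, and Z.~Zhang, Localization and unique continuation for the Anderson--Bernoulli model with long-range hopping on $\Z$, arXiv:2607.03472.

\bibitem{Merz} K.~Merz, A H\"ormander spectral multiplier theorem for fractional Hardy operators, arXiv:2610.31532.

\bibitem{Shi} Y.~Shi, A multi-scale analysis proof of the power-law localization for random operators on $\Z^d$, \emph{J. Differential Equations} 297 (2021), 201--225.

\bibitem{SWY} Y.~Shi, L.~Wen, and D.~Yan, Localization for random operators on $\Z^d$ with the long-range hopping, \emph{Ann. Henri Poincar\'e} 27 (2026), 2243--2272.

\bibitem{SS} B.~Simon and T.~Spencer, Trace class perturbations and the absence of absolutely continuous spectra, \emph{Comm. Math. Phys.} 125 (1989), 113--125.

\bibitem{SW} B.~Simon and T.~Wolff, Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians, \emph{Comm. Pure Appl. Math.} 39 (1986), 75--90.

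\bibitem{YO} C.~Yeung and Y.~Oono, A conjecture on nonlocal random tight-binding models, \emph{Europhys. Lett.} 4 (1987), 1061--1065.

\bibitem{Yomdin} Y.~Yomdin, The geometry of critical and near-critical values of differentiable mappings, \emph{Math. Ann.} 264 (1983), 495--515.

\end{thebibliography}

\end{document}
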